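# Edge universality for sample covariance matrices with an arbitrary population

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which sequences of population covariances make the largest eigenvalues of a real sample covariance matrix behave as they do for Gaussian data, and we find all the universal limit laws. No assumption is made on the dimension or on the regularity of the spectral edge. The observations may have dependent coordinates and only $4+\epsilon$ moments. Consequences include a Lindeberg-type condition for the Tracy–Widom law, and universality of the critical Baik–Ben Arous–Péché transition for a general bulk, general spike directions and general fourth moments. The proof uses no local law.

## 1. Introduction

### 1.1 Setting

Let $y_1,\dots,y_n\in\mathbb R^p$ be independent and let $Y=(y_1,\dots,y_n)$. Let $\Sigma\neq0$ be positive semidefinite, with eigenvalues $\sigma_1\ge\sigma_2\ge\cdots$. We study the eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ of $n^{-1}\Sigma^{1/2}YY^T\Sigma^{1/2}$ as $n\to\infty$. Everything may depend on $n$.

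Write $\|\cdot\|_s$ for Schatten norms and $\|\cdot\|$ for the operator norm. We assume that, for a fixed $q\in(2,3]$ and all matrices $B$,
$$\mathbb E\,y_iy_i^T=I,\qquad \|y_i^TBy_i-\operatorname{tr}B\|_{L^q}\le K\|B\|_2. \tag{Q}$$
This holds with bounded $K$ for independent standardized coordinates with bounded moments of order $2q$ [BS, Lemma B.26]. It also holds with bounded $K$ for all isotropic log-concave vectors, by [L] and the equivalence of moments of polynomials.

Following El Karoui [EK], define $w\in(0,1/\sigma_1)$ by
$$a_j=\frac{w\sigma_j}{1-w\sigma_j},\qquad \sum_j a_j^2=n,$$
and put
$$N=\Big(n+\sum_ja_j^3\Big)^{1/3},\qquad \xi_j=\frac{nw\lambda_j-n-\sum_ia_i}{N},\qquad \rho=\frac{N^2}{n}.$$
Since $a_1^3\le N^3\le n(1+a_1)$, we have $\rho\to0$ if and only if $a_1=o(\sqrt n)$.

Spectra, padded with $-\infty$, are regarded as points of the compact space $\mathcal X$ of nonincreasing sequences in $[-\infty,\infty]$, with the product topology.

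### 1.2 Previous results

Baik, Ben Arous and Péché [BBP] found the phase transition in Johnstone's spiked model [J] for complex Gaussian data. Féral and Péché [FP] asked whether it is universal. They proved this for complex data with diagonal spiked $\Sigma$ and independent, symmetric, sub-Gaussian entries, assuming a Gaussian fourth moment at and above the threshold. The real critical case was left open. Its Gaussian version was solved by Mo [Mo] in rank one, and by Bloemendal and Virág in general. Their theorem is the only random matrix limit theorem we use.

**Theorem BV** ([BV, Theorem 1.3]). *Let $n,p\to\infty$ in any manner. Let $Z$ have $n$ independent centered Gaussian columns in $\mathbb R^p$ with covariance $\operatorname{diag}(\ell_1,\dots,\ell_k,1,\dots,1)$. Put $m_{n,p}=(n^{-1/2}+p^{-1/2})^{-2/3}$. If $m_{n,p}(1-\sqrt{n/p}\,(\ell_i-1))\to\omega_i\in\mathbb R$ for each $i$, then*
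$$\Big(m_{n,p}^2(np)^{-1/2}\big[\lambda_j(ZZ^T)-(\sqrt n+\sqrt p)^2\big]\Big)_{j\ge1}$$
*converges to a law $\mathrm{BV}(\omega_1,\dots,\omega_k)$, that of minus the spectrum of the multivariate stochastic Airy operator.*

For $k=0$ this is the GOE Airy process, whose first point has the Tracy–Widom law.

Spikes outside the critical window were analyzed in [BY, BKYY]. For general $\Sigma$ and independent entries, the Tracy–Widom law is known under the regularity condition $a_1=O(1)$ [EK, BPZ, LS, KY]. The optimal tail condition for diagonal $\Sigma$ is in [DY].

For dependent coordinates, the best result I know is that of Chen and Lyu [CL], which extends [BX] and uses the local laws of [FMPW, MM]. It gives the Tracy–Widom law when (Q) holds for every $q<\infty$, $p/n$ converges in $(0,\infty)\setminus\{1\}$, $\Sigma$ and $\Sigma^{-1}$ are bounded, and $a_1=O(1)$. These assumptions exclude the phase transition.

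### 1.3 New results

**Theorem 1 (when universality holds).** *For any sequence of covariances, the following are equivalent.*

1. *$a_1=o(\sqrt n)$.*
2. *For all data satisfying (Q) with bounded $K$, and all $\phi\in C(\mathcal X)$, we have $\mathbb E\phi(\xi)-\mathbb E\phi(\xi^{\rm Gauss})\to0$. Here $\xi^{\rm Gauss}$ comes from Gaussian data with the same $\Sigma$.*

To describe the limits, take $k\ge0$, numbers $\varepsilon_1,\dots,\varepsilon_k,\gamma>0$, and $v=\sum_{i\le k}\varepsilon_i^2$. Let $\mathcal B(\varepsilon_1,\dots,\varepsilon_k;\gamma)$ be the law of
$$\Big(\gamma^{1/3}\zeta_j-\frac{v^2}{4\gamma}-\sum_{i\le k}\varepsilon_i\Big)_{j\geq 1},\qquad \zeta\sim\mathrm{BV}(\omega),\quad \omega_i=\frac{\gamma^{1/3}}{\varepsilon_i}-\frac{v}{2\gamma^{2/3}}. \tag{1}$$

**Theorem 2 (the limit laws).** *Suppose $a_1=o(\sqrt n)$ and $a_j/N\to\varepsilon_j$ for every $j$. Assume (Q) with $K$ bounded or, more generally, with*
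$$K^C\rho\to0\quad\text{for every }C. \tag{K}$$
*Then $\xi$ converges in distribution to a law $\mathcal A_\varepsilon$ depending only on $\varepsilon$, whose first coordinate is almost surely finite.*

*Put $\gamma_k=1-\sum_{i\le k}\varepsilon_i^3$. If $\varepsilon$ has exactly $k$ nonzero entries and $\gamma_k>0$, then $\mathcal A_\varepsilon=\mathcal B(\varepsilon_1,\dots,\varepsilon_k;\gamma_k)$. In general, $\mathcal A_\varepsilon$ is the limit of $\mathcal B(\varepsilon_1,\dots,\varepsilon_k;\gamma_k+\tau)$ as $\tau\downarrow0$ and $k$ increases to the number of nonzero entries.*

Since $a_j\le N$, the limits $\varepsilon_j$ always exist along a subsequence. So Theorem 2 gives all subsequential limits, and it proves that 1 implies 2 in Theorem 1.

**Corollary 3.** *Assume (Q) and (K).*

*(a) If $a_1^3=o(n+\sum_j a_j^3)$, then $\xi$ converges to the GOE Airy process.*

*(b) Let $\Sigma_0$ satisfy the condition in (a), with parameters $w_0,a_j^0,N_0$. Let $\Sigma=\Sigma_0\oplus\operatorname{diag}(\pi_1,\dots,\pi_k)$ in some orthonormal basis, with $N_0(1-w_0\pi_i)\to\omega_i\in\mathbb R$. Then*
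$$\Big(N_0^{-1}\big(nw_0\lambda_j-n-\textstyle\sum_ia^0_i\big)\Big)_{j\ge1}\Rightarrow\mathrm{BV}(\omega_1,\dots,\omega_k).$$

Part (a) contains the theorem of [CL]. It also applies whenever the multiplicity of $\sigma_1$ tends to infinity, whatever $p$ and the rest of the spectrum are. Part (b) covers the real critical case of [FP] and removes their fourth moment condition. To my knowledge, Theorem 2 is new even for real Gaussian data.

We treat only real data. By [DY], one cannot take $q<2$. The endpoint $q=2$ is not covered.

### 1.4 Method

We add the observations one at a time while moving a barrier. This follows Batson, Spielman and Srivastava [BSS] and its probabilistic versions [SV, CT], and it is a discrete analogue of the characteristic flow [SW]. The new point is that the edge location, its scale and all the $\varepsilon_j$ are approximate martingales *at the fluctuation scale*.

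Only the last few observations then need to be replaced by Gaussian ones, in the manner of [PY]. A second martingale estimate shows that their fourth cumulants do not matter. Finally, an interpolation between population spectra reduces Gaussian data to Theorem BV.

Scalars stand for multiples of the identity. We enlarge $K\ge1$ so that Gaussian vectors satisfy (Q). Small exponents $c>0$ depend only on $q$. We use the identity
$$\operatorname{tr}(P+\beta Pyy^TP)^j=\operatorname{tr}P^j+\sum_{l=1}^j\frac jl\sum_{\substack{j_1+\dots+j_l=j\\ j_i\ge1}}\ \prod_{i=1}^l\beta\, y^TP^{j_i+1}y, \tag{2}$$
obtained by expanding $\log\det(1-t(P+\beta Pyy^TP))$ in $t$.

## 2. The barrier process

Start from $R_0>0$ with $\operatorname{tr}R_0<1$. As long as $R_k>0$ and $\operatorname{tr}R_k<1$, define
$$b_k=\frac1{1-\operatorname{tr}R_k},\qquad U_k=b_kR_k,\qquad R_{k+1}^{-1}=R_k^{-1}+b_k-y_{k+1}y_{k+1}^T.$$
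In this section $N\ge1$ is a free parameter. Fix an integer $k_*$ and a real number $m_0>k_*$. Put $m_k=m_0-k$ and $m_*=m_{k_*}$. Define
$$I_0=N\log b_k,\qquad I_1=\frac{m_kb_k+\sum_{i<k}b_i}{b_0N},\qquad I_2=\frac{m_k^2\operatorname{tr}U_k^2-m_k}{N^2},$$
$$I_3=\frac{m_k^3\operatorname{tr}U_k^3+m_k}{N^3},\qquad I_j=\frac{m_k^j\operatorname{tr}U_k^j}{N^j}\quad(j\ge4).$$

Let $\kappa$ be a deterministic, fully symmetric 4-tensor with norm at most 1 as an operator on $(\mathbb R^{p\times p},\|\cdot\|_2)$. Set
$$\Psi(U)=\langle\kappa,U^{\otimes4}\kappa\rangle,\qquad \Phi(U)=\operatorname{tr}\big[(\kappa(U)U)^2\big].$$
For $U>0$ and $\hat\kappa=(U^{1/2})^{\otimes4}\kappa$, these are the sums of squared entries of $\hat\kappa$ and of $\hat\kappa(I)$.

Both come from 4-linear forms bounded by $\prod\|B_i\|_2$. These forms are $\operatorname{tr}[\kappa(B_1\otimes B_2)\kappa(B_3\otimes B_4)]$, a trace of a product of four operators, and $\operatorname{tr}[\kappa(B_1)B_2\kappa(B_3)B_4]$.

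**Proposition 4.** *Fix $d\ge3$. Suppose $|I_2(0)|\le1$ and $I_3(0)\le2$, and let $\delta=N/\sqrt{m_*}$. There is an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\le CK^3\delta^c$ on which the process is defined up to time $k_*$ and*
$$|I_j(k)-I_j(0)|\le\sqrt\delta\le\tfrac12\qquad(j\le d,\ k\le k_*). \tag{3}$$
*Moreover,*
$$\mathbb E\,1_{\mathcal G}(\Psi+\Phi)(U_{k_*})\le CK^7N^{-4}(N^2/m_0)^c. \tag{4}$$
*Here $C$ depends only on $q$ and $d$.*

**Proof.** We may assume that $K^2\delta$ is smaller than a suitable constant. Otherwise take $\mathcal G=\emptyset$.

**Step 1: one update.** Condition on the past at a time $k<k_*$ at which (3) holds, and drop the index $k$. Write
$$u_j=\operatorname{tr}U^j,\qquad h=m^{-1/2},\qquad r=N/m.$$
By (3) and $m\le2N^3$,
$$|u_2-h^2|\le2r^2,\quad \|U\|_3\le Cr,\quad h^2\le r\le\delta h,\quad h^4\le2r^3,\quad b\asymp b_0. \tag{5}$$
In particular $h^3\le Cr^2$. Put $P=U(1+U)^{-1}$, $Z_l=y^TP^ly-\operatorname{tr}P^l$ and
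$$X=1+|Z_1|/h+\sum_{l=2}^{d+1}|Z_l|/r^l.$$
By (Q), $\|X\|_{L^q}\le CK$. Call the step *good* if $hX\le1/2$, and write $1_g$ for the indicator of this event.

We have $b=1+\operatorname{tr}U$ and $R^{-1}+b=bP^{-1}$. On a good step, the Sherman–Morrison formula gives $bR_+=U+\Delta>0$, where
$$\Delta=\beta Pyy^TP-UP,\qquad \beta=(1+\operatorname{tr}UP-Z_1)^{-1}.$$
Hence
$$b_+=\frac b{1-\operatorname{tr}\Delta},\qquad U_+=\frac{U+\Delta}{1-\operatorname{tr}\Delta}. \tag{6}$$

**Step 2: conserved quantities.** Write $\mathcal M(s)$ for a variable that equals $W+O(shX^2)$ on a good step, where $W$ is centered and $|W|\le CsX$ always. On a good step it is $O(sX)$. Therefore a product $\mathcal M(s)\mathcal M(s')$ with $s'\le Ch$ is again $\mathcal M(s)$. Since $1-1_g\le2hX$,
$$|\mathbb E1_g\mathcal M(s)|\le CK^2sh,\qquad \mathbb E1_g\mathcal M(s)^2\le CK^2s^2. \tag{7}$$

By (5), $\beta=1+\mathcal M(h)$ and $\beta y^TP^ly=u_l+\mathcal M(r^l)$ for $2\le l\le d+1$. Also
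$$u_2/r=O(r^{1/2}),\qquad u_l/r^{l-1}=O(r)\quad(l\ge3). \tag{8}$$
Apply (2) to $U+\Delta=P+\beta Pyy^TP$. Each product in (2) equals $\prod u_{j_i+1}+\mathcal M(r^{j+1})$. By (8), the deterministic product is $O(r^{j+2})$ unless it is $u_{j+1}$, $u_2u_j$, or $u_2^3$ with $j=3$. Since $\operatorname{tr}P^j=u_j-ju_{j+1}+O(r^{j+2})$, we obtain
$$\operatorname{tr}(U+\Delta)^j=u_j+D_j+\mathcal M(r^{j+1}), \tag{9}$$
where
$$D_1=0,\qquad D_2=u_2^2,\qquad D_3=3u_2u_3+u_2^3,\qquad D_j=ju_2u_j\quad(j\ge4).$$
In particular $\operatorname{tr}\Delta=\mathcal M(r^2)$ is small, so the process remains defined after a good step. By (6) and (8), the right side of (9) also describes $\operatorname{tr}U_+^j$ for $j\ge2$.

Substituting $u_2=1/m+O(r^2)$ gives
$$(m-1)^2(u_2+D_2)-(m-1)=m^2u_2-m+O(N^2r^2),$$
$$(m-1)^3(u_3+D_3)+(m-1)=m^3u_3+m+O(N^3r^2),$$
$$(m-1)^j(u_j+D_j)=m^ju_j+O(N^jr^2)\qquad(j\ge4).$$
The increment of $I_0$ is $\mathcal M(Nr^2)$, and $Nr\le1$. The increment of $I_1$ is $(m-1)(b_+-b)/(b_0N)$. Thus **every $I_j$ has increment $\mathcal M(r)$.**

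Call time $k$ *active* if all steps up to $k$ were good and (3) holds up to $k$. Let $\mathcal G$ be the event that $k_*$ is active. Summing over $k<k_*$,
$$\sum rh\le C\delta,\qquad\sum r^2\le C\delta^2,\qquad \sum h^q\le C\delta^{q-2}.$$
The probability of a bad step from an active time is therefore at most $CK^q\delta^{q-2}$. By (7) and Doob's inequality, the partial sums of the increments over good steps from active times have expected maximum modulus at most $CK^2\delta$. Markov's inequality now gives the bound on $\mathbb P(\mathcal G^c)$.

**Step 3: drift of $\Psi$ and $\Phi$.** We expand these quartic forms at $U$, at an active time. Put $B=yy^T-I$ and $W=h^2+r^2X\le2h^2X$. Then $\|PBP\|_2\le CW$, and on a good step $\|\Delta-PBP\|_2\le ChXW$.

Discard the cubic and quartic terms in $1_g\Delta$, and replace $1_g\Delta$ by $PBP$ in the quadratic terms. As $\|U\|_2\le Ch$, the error in expectation is at most
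$$Ch^2\,\mathbb E[\min(1,hX)W^2]\le \mathcal E:=CK^3(h^7+r^4h^q).$$

For the remaining terms, conjugate by $U^{-1/2}$. Put
$$T=U(1+U)^{-2},\qquad \hat B=T^{1/2}BT^{1/2},\qquad \hat\Delta=U^{-1/2}\Delta U^{-1/2}=\beta\hat B+(\beta-1)T-TU.$$
Then
$$\Psi(U+\Delta)=\langle\hat\kappa,(1+\hat\Delta)^{\otimes4}\hat\kappa\rangle,\qquad \Phi(U+\Delta)=\operatorname{tr}\big[(\hat\kappa(1+\hat\Delta)\cdot(1+\hat\Delta))^2\big].$$

By duality, (Q) gives $\|\mathbb E\psi B\|_2\le K\|\psi\|_{L^2}$ for every scalar variable $\psi$. Take $\psi=1_g\beta-1=O(hX)$, and apply (7) to $\beta-1$. This yields $\|\mathbb E1_g\hat\Delta\|_2\le CK^2rh$. So the two linear terms are at most $CK^2rh\Psi$ and $CK^2rh(\Phi+\sqrt{\Psi\Phi})$.

Let $\Gamma=\mathbb E\,\hat B\otimes\hat B$. Since $\mathbb E\operatorname{tr}(M^TBMB)=\mathbb E(y^TMy)^2-\|M\|_2^2$, (Q) gives
$$\langle M,\Gamma M\rangle\le(\operatorname{tr}TM)^2+CK^2r^2\|M\|_2^2. \tag{10}$$
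So the quadratic term of $\Psi$ is at most $6\|\hat\kappa(T)\|_2^2+CK^2r^2\Psi$. We bound $\|\hat\kappa(T)\|_2$ in two ways.

First, $\hat\kappa(T)=U^{1/2}\kappa(P^2)U^{1/2}$ has Hilbert–Schmidt norm at most $Cr^3$.

Second, let $J_{ij}$ map matrices to 4-tensors by inserting $T$ in slots $i,j$. Then $\|J_{ij}\|^2=\|T\|_2^2$, and $\|J_{ij}^*J_{kl}\|\le\|T\|^2$ if the two pairs share exactly one index. Group the six pairs as $\{12,13,14\}$ and $\{23,24,34\}$. Bounding the block Gram matrix of each group gives
$$6\|\hat\kappa(T)\|_2^2=\sum_{i<j}\|J_{ij}^*\hat\kappa\|_2^2\le2(\|T\|_2^2+2\|T\|^2)\Psi\le(2h^2+Cr^2)\Psi.$$

Using $\Psi\le Ch^4$, the two bounds give
$$\mathbb E1_g\Psi(U+\Delta)\le\Psi+CK^3rh^5, \tag{11}$$
$$\mathbb E1_g\Psi(U+\Delta)\le(1+2h^2+CK^2rh)\Psi+\mathcal E. \tag{12}$$

With $A=\hat\kappa(I)$, the quadratic term of $\Phi$ is
$$\langle A,\Gamma A\rangle+\mathbb E\|\hat\kappa(\hat B)\|_2^2+4\mathbb E\operatorname{tr}(\hat\kappa(\hat B)A\hat B).$$
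The first summand is at most $(h^2+CK^2r^2)\Phi$, by (10). The second is at most $CK^2r^2\Psi$, by (Q) applied to each entry. The covariance operator of $B$ has norm at most $K^2$, so that of $\hat B$ has Hilbert–Schmidt norm at most $K^2\|T\|_2^2$. By Cauchy–Schwarz, the third summand is at most $CK^2h^2\sqrt{\Psi\Phi}$.

Set $\Theta=\Psi+c_1^2K^{-4}\Phi$, with $c_1$ a small constant. Then $c_1^2K^{-2}\sqrt{\Psi\Phi}\le c_1\Theta/2$. Since $K^2r/h\le K^2\delta$ is small, these bounds and (12) give
$$\mathbb E1_g\Theta(U+\Delta)\le\Big(1+\frac9{4m}\Big)\Theta(U)+C\mathcal E. \tag{13}$$

**Step 4: summation.** By homogeneity, (11) and (13) are recursions for the forms evaluated at $b_0R_k$ and multiplied by the indicator that $k$ is active.

Put $\rho_0=N^2/m_0$. If $m_*\ge N^2\rho_0^{-1/2}$, then (4) follows from $\Psi+\Phi\le Ch^4$. Otherwise let $k_1$ be the first time with $m_{k_1}\le N^2\rho_0^{-1/2}$. By (11) and the bound $\Phi\le Cr^2h^2$, the expectation of $\Theta$ at time $k_1$ is at most
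$$C\big(m_0^{-2}+K^3Nm_{k_1}^{-5/2}\big)\le CK^3N^{-4}\rho_0^{5/4}.$$
From time $k_1$ on, use (13). It multiplies this bound by at most $C(m_{k_1}/m_*)^{9/4}\le C\rho_0^{-9/8}$. It adds at most
$$CK^3\sum_{k}(m_k/m_*)^{9/4}\big(m_k^{-7/2}+N^4m_k^{-4-q/2}\big)\le CK^3N^{-2-q}.$$
Since $1/N\le2\rho_0$, this proves (4). ∎

## 3. Two equivalent matrices

Call a sequence of triples $(V,n,N)$, with $V>0$ and $n\to\infty$, *admissible* if
$$\rho=N^2/n\to0,\qquad \operatorname{tr}V^2=n+o(N^2),\qquad n+\operatorname{tr}V^3=(1+o(1))N^3.$$
Then eventually $1/N\le2\rho$ and $\|V\|\le2N$, and the dimension tends to infinity. The sequence has *type* $\varepsilon$ if $\lambda_j(V)/N\to\varepsilon_j$ for all $j$. Put $b=1+\operatorname{tr}V/n$ and
$$G=\frac{Y^TV(1+V)^{-1}Y-nb}{N},\qquad H=H(V)=\frac{YY^T-nb(V^{-1}+1)}{bN}.$$

In Theorem 2 we may restrict to the range of $\Sigma$ and take $V=w\Sigma(1-w\Sigma)^{-1}$. Then $\xi_j=\lambda_j(G)$. We will prove the theorem for $G$ and for $H$, for every admissible sequence.

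**Lemma 5.** *Let $H^\circ$ be $H$, or $H$ with one summand $y_iy_i^T$ deleted. For large $n$ and all $1\le L\le\rho^{-1/2}$, there are an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\le CK^3L^{-c}$ and a random number $x'$ with the following properties. On $\mathcal G$, we have $H^\circ<x'$, and $Q'=(x'-H^\circ)^{-1}$ satisfies*
$$|x'|\le CL^2,\qquad \|Q'\|_2\le C,\qquad|\operatorname{tr}Q'-N(b-1)|\le CL.$$
*Also $\mathbb E1_{\mathcal G}(\Psi+\Phi)(Q')\le CK^7L^4\rho^c$. Here $C$ depends only on $q$. For fixed $L$ and large $n$, we also have $\|Q'\|\ge c_L>0$ on $\mathcal G$.*

**Proof.** Put $\ell=L/N=o(1)$ and $V_L=V(1+\ell V)^{-1}$. Run the barrier from $R_0=V_L/(nb)$ through all $k_*\in\{n-1,n\}$ observations. Then
$$\frac b{b_0}=1+\frac\ell n\operatorname{tr}VV_L,\qquad U_0=\frac{V_L}{n+\ell\operatorname{tr}VV_L}.$$
Let $D=\operatorname{tr}V^2-\operatorname{tr}V_L^2$. Working eigenvalue by eigenvalue, we find
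$$\max\big(C^{-1}\operatorname{tr}V^3/N,\ 2\ell\operatorname{tr}V_L^3\big)\le D\le2\ell\operatorname{tr}V^3\le CLN^2=o(n).$$
In particular $\operatorname{tr}VV_L=n+O(LN^2)$.

Apply Proposition 4 with $m_0=1/\operatorname{tr}U_0^2$ and with scale $\tilde N=(m_0+m_0^3\operatorname{tr}U_0^3)^{1/3}$. We have
$$m_*=(1+o(1))(2\ell n+D)+o(N^2),\qquad \tilde N^3=(1+o(1))(n+\operatorname{tr}V_L^3).$$
Thus $N/(CL)\le\tilde N\le2N$, and
$$CLN^2\ge m_*\ge C^{-1}\max(N^2,L\tilde N^3/N)\ge C^{-1}L^{2/3}\tilde N^2.$$
Hence $\delta\le CL^{-1/3}$, which gives the probability bound.

On $\mathcal G$ we have $R_{k_*}^{-1}=bN(x'-H^\circ)$, where
$$bNx'=nb(\ell-1)+\sum_{i<k_*}b_i.$$
Conservation of $I_0$ and $I_1$ gives
$$\sum_{i<k_*}b_i=k_*b_0+O\big(b_0(\tilde N+m_*/\tilde N)\big)=nb_0+O(bL^2N).$$
Also $b_0/b=1-\ell+O(\ell L\rho+\ell^2)$. Therefore $|x'|\le CL^2$.

Finally, $b/b_{k_*}=1+O(L/N)$ and
$$Q'=N(b/b_{k_*})U_{k_*},\qquad \operatorname{tr}Q'=N(b-b/b_{k_*}).$$
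The upper bounds now follow from (3) and (4). For fixed $L$, conservation of $I_3$ gives $m_*^3\operatorname{tr}U_{k_*}^3\ge\tilde N^3/4$ for large $n$. The inequality $\|U\|\ge\operatorname{tr}U^3/\operatorname{tr}U^2$ then gives the lower bound. ∎

In particular, $\lambda_1(H)$ is tight when $K$ is bounded.

For fixed $x\in\mathbb R$ put $V_x=V/(1+Nx/n)$ and $b_x=1+\operatorname{tr}V_x/n$. Then $(V_x,n,N)$ is admissible and has the same type as $(V,n,N)$. Moreover $b_x(n+Nx)=nb+Nx$. So $b_x/b\to1$ and
$$M(x):=\frac{YY^T-(nb+Nx)(V^{-1}+1)}{bN}=\frac{b_x}b\big(H(V_x)-x\big). \tag{14}$$

**Lemma 6.** *Suppose*
$$\lim_{L\to\infty}\sup_x\limsup_n\mathbb P\big(\lambda_1(H(V_x))>L\big)=0.$$
*Then the distance in $\mathcal X$ between the spectra of $G$ and $H$ tends to zero in probability.*

**Proof.** Put $z_j(x)=\lambda_j(M(x))+x$. Then $z_j(0)=\lambda_j(H)$. By Sylvester's law of inertia, $\lambda_j(G)>x$ if and only if $z_j(x)>x$. Since $M(x)$ is affine in $x$, each sum $z_1+\dots+z_i$ is convex.

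Given $\eta>0$, there is $L$ such that, for every fixed $A$, we have $z_1(\pm A)\le L$ with probability at least $1-\eta-o(1)$. On this event $z_1\le L$ on $[-A,A]$.

Fix $j$ and $B\le A/2$. Suppose $z_j(x_0)\ge-B$ for some $|x_0|\le B$. For $i\le j$, the convex function $z_1+\dots+z_i$ is at most $jL$ on $[-A,A]$ and at least $-jB$ at $x_0$. It therefore varies by $O(j(L+B)B/A)$ on $[-B,B]$, and so does $z_j$. The truncations of $\lambda_j(G)$ and $\lambda_j(H)$ to $[-B,B]$ then differ by at most this amount.

If there is no such $x_0$, both truncations equal $-B$. Now let $n\to\infty$ and then $A\to\infty$. ∎

## 4. Test functions

Fix $x\in\mathbb R$ and $\mu\ge0$. For a symmetric matrix $M<x$ put
$$Q=(x-M)^{-1},\qquad t_1=\operatorname{tr}Q-\mu,\qquad t_j=\operatorname{tr}Q^j\quad(j\ge2).$$
If $M<x'\le x$, then
$$(x-x')\,t_2(x)\le t_1(x')-t_1(x)\le(x-x')\,t_2(x'). \tag{15}$$

A *test function* has the form $F(M)=1_{\{M<x\}}f(t_1,\dots,t_d)$, with $d\ge2$ and $f\in C_c^\infty(\mathbb R^d)$. Since $t_j\le t_2^{j/2}$ for $j\geq 2$, a test function times a polynomial in the $t_j$ is again a test function. The constants in Lemmas 8 and 9 depend only on $f$, and not on $\mu$ or the matrix size.

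A sequence of random matrices $M_n$, with parameters $\mu_n$, is *tame* if for each $\eta>0$ there are $x$ and $L$ such that
$$\liminf_n\mathbb P(M_n<x,\ |t_1|+t_2\le L)\ge1-\eta.$$

**Lemma 7.** *Let $M_n$ be tame, let $\phi\in C(\mathcal X)$ with $|\phi|\le1$, and let $\eta>0$. There are test functions $F_1,F_2$, with $x$ and $f$ independent of $n$, such that for any random symmetric matrices $M_n'$,*
$$\limsup_n|\mathbb E\phi(M_n)-\mathbb E\phi(M_n')|\le4\eta+\sum_{i=1}^2\limsup_n|\mathbb EF_i(M_n)-\mathbb EF_i(M_n')|.$$

**Proof.** Take $x,L$ from tameness. Let $F_1$ be given by a smooth function of $(t_1,t_2)$ with values in $[0,1]$, equal to 1 when $|t_1|+|t_2|\le L$ and to 0 when $|t_1|+|t_2|\ge L+1$.

The set $\{\xi\in\mathcal X:\xi_1<x,\ \sum(x-\xi_j)^{-2}\le L+1\}$ is compact. On it, $t_3,t_4,\dots$ are continuous and separate points. By Stone–Weierstrass, some polynomial in them is within $\eta$ of $\phi$ there. Let $F_2$ be this polynomial times $F_1$. Then $|\phi-F_2|\le\eta+1-F_1$ everywhere, which gives the claim. ∎

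For $\alpha>0$ and $\iota\in\{0,1\}$, set
$$M_+=M+\frac{\alpha}{1+\mu\alpha}yy^T-\iota\alpha,\qquad s_1=y^TQy-\mu,\qquad s_j=y^TQ^jy\quad(j\ge2).$$

**Lemma 8.** *For every test function $F$ there are $L_0,\alpha_0>0$ such that the following holds for $\alpha\le\alpha_0$. Both $F(M)$ and $F(M_+)$ vanish unless $M$ lies in $\mathcal S=\{M<x,\ |t_1|+t_2\le L_0\}$. For $M\in\mathcal S$ and $1\le k\le4$,*
$$F(M_+)=F(M)+\sum_{l=1}^{k-1}\alpha^lp_l+O\big((\alpha X)^k\big),\qquad X=1+|s_1|+s_2.$$
*Here $p_l$ is a polynomial of degree at most $l$ in the $s_j$, whose coefficients are test functions of $M$. Moreover $p_1=\sum_jj\,\partial_jf\cdot(s_{j+1}-\iota t_{j+1})$, and $p_2$ has no $s_1^2$ term.*

**Proof.** Suppose $F(M_+)\ne0$. By interlacing, $t_2(M-\iota\alpha)\le t_2(M_+)$ and
$$0\le t_1(M_+)-t_1(M-\iota\alpha)\le\|(x-M_+)^{-1}\|.$$
For small $\alpha$, undoing the shift at most doubles the resolvent. With (15), this gives $M\in\mathcal S$.

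Now let $M\in\mathcal S$, so that $s_j\le Cs_2$ for $j\ge2$. Put $P=Q(1+\iota\alpha Q)^{-1}$. If $\alpha X\le1/4$, then $M_+<x$ and
$$(x-M_+)^{-1}=P+\beta Pyy^TP,\qquad \beta=\frac{\alpha}{1-\alpha(y^TPy-\mu)}.$$
By (2), the $k$-th derivative of $F(M_+)$ in $\alpha$ is $O(X^k)$ in this range. Its Taylor coefficients have the stated form; $s_1$ enters only through $\beta$, which always multiplies some $s_j$ with $j\ge2$.

If $\alpha X>1/4$, the remainder bound is immediate, because $F$ is bounded and $p_l=O(X^l)$. ∎

## 5. Gaussian data

For a finite list $\alpha=(\alpha_i)$ of positive numbers and independent standard Gaussian vectors $g_i$, put
$$M_\alpha=M_0+\sum_i\Big(\frac{\alpha_i}{1+\mu\alpha_i}g_ig_i^T-\alpha_i\Big),\qquad P_k=\sum_i\alpha_i^k.$$

**Lemma 9.** *For any two lists $\alpha,\alpha'$, any symmetric $M_0$ and any test function $F$,*
$$|\mathbb EF(M_\alpha)-\mathbb EF(M_{\alpha'})|\le C\big(|P_2-P_2'|+|P_3-P_3'|+P_4+P_4'\big).$$

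**Proof.** Apply Lemma 8 with $\iota=1$ and $y$ Gaussian. The term $p_1$ has mean zero. By Wick's formula, the moments of the $s_j$ are polynomials in the $t_j$. So there are test functions $F^{[2]},F^{[3]}$ such that, uniformly in $M$ and in the scalar $\alpha>0$,
$$\mathbb EF(M_+)=F(M)+\alpha^2F^{[2]}(M)+\alpha^3F^{[3]}(M)+O(\alpha^4). \tag{16}$$
(For $\alpha>\alpha_0$ this follows from boundedness.) In particular, adding one summand changes the expectation of any test function by $O(\min(1,\alpha^2))$.

Form $M^u$ by keeping each summand of $M_\alpha$ with probability $1-u$ and each summand of $M_{\alpha'}$ with probability $u$, all independently. The derivative of $\mathbb EF(M^u)$ in $u$ is a signed sum over the summands. Each term is the expected effect of adding that summand to $M^u$ with that summand omitted.

Apply (16) to each term. Then restore the omitted summand inside $F^{[2]}$ and $F^{[3]}$, at a cost $O(\alpha_i^4)$. The derivative equals
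$$(P_2'-P_2)\mathbb EF^{[2]}(M^u)+(P_3'-P_3)\mathbb EF^{[3]}(M^u)+O(P_4+P_4').$$
Integrate over $u\in[0,1]$. ∎

**Proposition 10.** *For Gaussian data and an admissible sequence of type $\varepsilon$, the spectra of $G$ and $H$ converge to a law $\mathcal A_\varepsilon$ with the properties stated in Theorem 2.*

**Proof. Step 1: $G$ is tame with $\mu=N$.** Given $\eta$, Lemma 5 and (15) provide $x_0$ and $L$ such that the following holds with probability at least $1-\eta$. For both $x\in\{x_0,x_0+1\}$, we have $H(V_x)<x$ and $|t_1|+t_2\le L$, with parameter $N(b_x-1)$.

On this event $G<x$, by (14). By interlacing, similar bounds hold when the $i$-th observation is deleted. Let $Q^{(i)}$ be the resulting resolvent, and let $s^{(i)}=y_i^TQ^{(i)}y_i-N(b_x-1)$. The Schur complement formula gives
$$[(x-G)^{-1}]_{ii}=\frac N{n+Nx}\cdot\frac1{1-s^{(i)}/N}.$$

The event that the bounds hold for $Q^{(i)}$ is independent of $y_i$. On it, $s^{(i)}$ has bounded fourth moment. Since $n/N^4\to0$, we may discard the event that some $|s^{(i)}|$ exceeds $N/2$. Then
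$$|\operatorname{tr}(x-G)^{-1}-N|\le C\rho|x|+\frac Cn\sum_i|s^{(i)}|,$$
which is bounded in probability. Finally, (15) bounds $t_2$ at $x_0+1$.

**Step 2: a reference model.** Let $a_j$ be the eigenvalues of $V$. By rotation invariance, $G$ has the law of $M_\alpha$ with $\alpha_j=a_j/N$, $\mu=N$ and $M_0=-n/N$.

Fix $k\ge0$ with $\varepsilon_1,\dots,\varepsilon_k>0$, and fix $\tau\in[0,1]$ with $\gamma:=\gamma_k+\tau>0$. Set
$$S_2=\sum_{j>k}a_j^2,\quad S_3=\tau N^3+\sum_{j>k}a_j^3,\quad p'=\lceil S_2^3/S_3^2\rceil,\quad\theta=\sqrt{S_2/p'}.$$
Then $p'\ge\rho^{-3}/C$, $p'\theta^3\sim S_3$ and $\theta=o(N)$.

Let $G'$ be obtained from $G$ by replacing $(a_j)_{j>k}$ with $p'$ copies of $\theta$. Condition on the first $k$ summands and apply Lemma 9. For every test function,
$$\limsup_n|\mathbb EF(G)-\mathbb EF(G')|\le C(\tau+\varepsilon_{k+1}). \tag{17}$$

**Step 3: the limit of $G'$.** Up to an affine map, $G'$ has the top eigenvalues of the Wishart matrix in Theorem BV. The dimension is $\bar p=p'+k$, and the spikes are
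$$\ell_i=\frac{a_i(1+\theta)}{\theta(1+a_i)}.$$
Put $v=\sum_{i\le k}\varepsilon_i^2$, and define $e$ by $\theta=\sqrt{n/\bar p}\,(1-e)$. Admissibility gives
$$e=(v/2+o(1))\rho,\qquad n(1+\theta)\sim\gamma N^3,\qquad m_{n,\bar p}\sim\gamma^{-2/3}\rho^{-1}.$$
Consequently,
$$1-\sqrt{n/\bar p}\,(\ell_i-1)=1-\frac1{1-e}\Big(1-\frac{1+\theta}{1+a_i}\Big)=\rho\Big(\frac\gamma{\varepsilon_i}-\frac v2+o(1)\Big).$$
So Theorem BV applies with the $\omega_i$ of (1). The scale and the centering satisfy
$$\frac\theta{1+\theta}\frac{\sqrt{n\bar p}}{m_{n,\bar p}^2}\sim\gamma^{1/3}N,$$
$$\frac\theta{1+\theta}(\sqrt n+\sqrt{\bar p})^2-n-\bar p\theta=-\frac{ne^2}{1+\theta}=-\Big(\frac{v^2}{4\gamma}+o(1)\Big)N.$$
The centering used in $G'$ is $n+\bar p\theta+N(\sum_{i\le k}\varepsilon_i+o(1))$. Hence the spectrum of $G'$ converges to $\mathcal B(\varepsilon_1,\dots,\varepsilon_k;\gamma)$.

**Step 4: conclusion.** Let $\phi\in C(\mathcal X)$. By Lemma 7 and (17),
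$$\limsup_n\Big|\mathbb E\phi(G)-\int\phi\,d\mathcal B(\varepsilon_1,\dots,\varepsilon_k;\gamma_k+\tau)\Big|$$
tends to zero as $\tau+\varepsilon_{k+1}\to0$. It equals zero if $\tau=\varepsilon_{k+1}=0$.

Thus $\mathbb E\phi(G)$ and the integrals converge to a common limit, which depends only on $\varepsilon$ and $\phi$. Since $\mathcal X$ is compact, this defines $\mathcal A_\varepsilon$. By Lemmas 5 and 6, $H$ has the same limit, and the first coordinate is almost surely finite. ∎

## 6. Proof of Theorem 2

Let $(V,n,N)$ be admissible of type $\varepsilon$, and assume (K). Put $m=\lceil N^2\rho^{-c_2}\rceil$, where $c_2\in(0,1)$ is chosen below. Let $H'$ be $H$ with the last $m$ observations replaced by independent standard Gaussian vectors.

**Step 1: $H'$ is tame and converges to $\mathcal A_\varepsilon$.** Apply Proposition 4 with $R_0=V/(nb)$, $m_0=n$ and $k_*=n-m$. Here $b_0=b$ and $U_0=V/n$. By (K), every $I_j$ changes by $o(1)$ in probability.

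Put all $n$ on one probability space. Every subsequence has a further subsequence along which all these changes tend to zero almost surely. It suffices to argue along such a subsequence.

Let $V_*=mU_{k_*}$ and $b_*=b_{k_*}=1+\operatorname{tr}V_*/m$. Conservation of $I_2$ and $I_3$ says that $(V_*,m,N)$ is admissible. Conservation of $I_j$ for $j\ge4$ gives $\operatorname{tr}(V_*/N)^j\to\sum_i\varepsilon_i^j$. These power sums determine the limits of the ordered eigenvalues, so the type is again $\varepsilon$.

Conservation of $I_0$ and $I_1$ gives
$$b_*/b=1+o(1/N),\qquad nb=mb_*+\sum_{i<k_*}b_i+o(bN).$$
Since $R_{k_*}^{-1}=mb_*V_*^{-1}$, it follows that
$$nb(V^{-1}+1)-\sum_{i\le k_*}y_iy_i^T=mb_*(V_*^{-1}+1)+o(bN)I.$$
Therefore $H'=(b_*/b)H_*+o(1)I$, where $H_*$ is the matrix $H$ built from $(V_*,m,N)$ and the $m$ Gaussian vectors. Proposition 10, applied conditionally on $y_1,\dots,y_{k_*}$, gives the convergence.

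Tameness with $\mu=N(b-1)$ follows from Lemma 5 for $H_*$, from (15), and from the relation $(b/b_*)N(b_*-1)=N(b-1)+o(1)$.

**Step 2: replacing the last $m$ observations.** By Lemma 7, it suffices to prove $\mathbb EF(H)-\mathbb EF(H')\to0$ for each test function $F$ with $\mu=N(b-1)$.

Replace the observations one at a time. At the step for $y_i$, let $H^\circ$ be the current matrix without that observation. Apply Lemma 8 with $M=H^\circ$, $\alpha=1/N$ and $\iota=0$. The remainder after order two is $O(\min\{(X/N)^2,(X/N)^3\})$. Its expectation is $O(K^3N^{-q})$.

The first moments of the $s_j$ agree for $y_i$ and for a Gaussian vector $g$. The expectations of $s_js_l$ differ by $K^2\langle Q^j,\kappa(Q^l)\rangle$, where
$$\kappa=K^{-2}\big(\mathbb Ey_i^{\otimes4}-\mathbb Eg^{\otimes4}\big).$$
This tensor is fully symmetric. It has operator norm at most 1, because it is a difference of two covariance operators of norm at most 1. Since $p_2$ has no $s_1^2$ term, one replacement costs at most
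$$CK^3N^{-q}+CK^2N^{-2}\max_{j\ge1,\ l\ge2}\mathbb E1_{\mathcal S}|\langle Q^j,\kappa(Q^l)\rangle|, \tag{18}$$
where $j,l\le d+1$.

Apply Lemma 5 to $H^\circ$. On $\mathcal S\cap\mathcal G$, the resolvent identity gives $Q=Q'(1+(x'-x)Q)$. Hence
$$Q=Q'^{1/2}(I+C_1)Q'^{1/2},\qquad Q^l=Q'^{1/2}C_lQ'^{1/2}\quad(l\ge2),$$
with $\|C_l\|_2\le CL^2$ for all $1\le l\le d+1$. By Cauchy–Schwarz, for $j\geq1$ and $l\ge2$,
$$|\langle Q^j,\kappa(Q^l)\rangle|\le CL^4\big(\Psi(Q')+\Phi(Q')\big)^{1/2}.$$
On $\mathcal S\setminus\mathcal G$ the left side is bounded. So the expectation in (18) is at most
$$CK^3L^{-c}+CK^{7/2}L^6\rho^{c/2}.$$

Take $L=\rho^{-c/20}$ and recall that $1/N\le2\rho$. Then (18) is at most $CK^6N^{-2}\rho^{c_3}$, with $c_3\in(0,1)$ depending only on $q$. Choose $c_2=c_3/2$. The $m$ replacements cost at most $CK^6\rho^{c_3/2}$ in total, which tends to zero by (K).

Thus the spectrum of $H$ converges to $\mathcal A_\varepsilon$. The same holds for $H(V_x)$, for every fixed $x$. So Lemma 6 applies, and the spectrum of $G$ converges to $\mathcal A_\varepsilon$. ∎

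**Proof of Corollary 3.** In (a), $\rho\le(1+a_1)/N\to0$ and $\varepsilon=0$, so Theorem 2 applies directly.

For (b), put $w(z)=w_0(1-z/N_0)$, with $z\ge0$ bounded. Let $a_j(z)$ be the values $w\sigma/(1-w\sigma)$ at $w=w(z)$, for the eigenvalues $\sigma$ of $\Sigma_0$. Then $a_j(z)\sim a_j^0$ uniformly. Since $da/d\log w=a+a^2$,
$$\sum_j a_j(z)^2=n-(2z+o(1))N_0^2.$$
The $i$-th spike contributes a value $a\sim N_0/(z+\omega_i)$. So the parameter $w$ of $\Sigma$ is $w(z+o(1))$, where $z>\max_i(0,-\omega_i)$ solves $2z=\sum_i(z+\omega_i)^{-2}$.

Put $\gamma=\lim(N_0/N)^3>0$. Up to ordering,
$$\varepsilon_i=\frac{\gamma^{1/3}}{z+\omega_i},\qquad\gamma_k=\gamma,\qquad v=2z\gamma^{2/3}.$$
The parameters in (1) are therefore the given $\omega_i$.

Finally, $\frac d{dw}\frac{n+\sum a}{w}=\frac{\sum a^2-n}{w^2}$. Integrating this for $\Sigma_0$ shows that the sequence in (b) equals
$$(\gamma^{-1/3}+o(1))\Big(\xi_j+\sum_i\varepsilon_i\Big)+z^2+o(1).$$
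Since $v^2/(4\gamma)=\gamma^{1/3}z^2$, (1) gives the limit $\mathrm{BV}(\omega)$. ∎

## 7. Necessity in Theorem 1

Suppose that $a_1/\sqrt n$ is bounded below along a subsequence. Pass to a further subsequence on which $N/\sqrt n$ converges. Rescale $\Sigma$ so that $w=1$, and work in its eigenbasis.

Let $g_j,h_i$ be independent standard Gaussian vectors in $\mathbb R^n$. Put
$$W=\sum_{j\ge2}\sigma_jg_jg_j^T,\qquad \Lambda_k=\lambda_1\Big(W+\sigma_1\sum_{i\le k}h_ih_i^T\Big).$$
Thus $\Lambda_k$ is $n\lambda_1$ for the Gaussian model in which $\sigma_1$ is repeated $k$ times. Its centering is
$$e_k=\min_{0<u<1/\sigma_1}\Big[\frac nu+\sum_{j\ge2}\frac{\sigma_j}{1-\sigma_ju}+\frac k{1/\sigma_1-u}\Big].$$

The first two terms form a convex function of $u$, with value $e_1-a_1$ and derivative $-a_1^2$ at $u=1$. Its tangent line gives a lower bound on $e_k$. The choice $u=1-\sqrt{k/n}$ gives an upper bound. For $k\le n/4$ we get
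$$e_1+2(\sqrt k-1)a_1\le e_k\le e_1+3\sqrt{kn}. \tag{19}$$

For $k\le n/4$, the enlarged model has $w\ge1/2$, and its largest $a_j$ is at most $\sqrt{n/k}$. Theorem 2 therefore applies to it whenever $k\to\infty$. By a diagonal argument, there is $k_0$ such that
$$\limsup_n\mathbb P(|\Lambda_k-e_k|>\sqrt n)\le0.01\qquad\text{for all }k\ge k_0.$$
Since $\Lambda_1\le\Lambda_{k_0}$, Gaussian data satisfy
$$\limsup_n\mathbb P\big(n\lambda_1>e_1+4\sqrt{k_0n}\big)\le0.01. \tag{20}$$

By (19), we can fix $k\ge k_0$ such that $t:=e_k-2\sqrt n\ge e_1+5\sqrt{k_0n}$. On the event $W<t$, put $Q=(t+\sqrt n-W)^{-1}$. Then $\sqrt n\|Q\|\le1$ and $(t-W)^{-1}\ge Q+\sqrt nQ^2$. By Chebyshev's inequality, outside an event of probability $0.01$,
$$\|(h_i^TQh_j)_{i,j\le k}\|\le\operatorname{tr}Q+C_k\|Q\|_2,$$
$$h_1^T(t-W)^{-1}h_1\ge\operatorname{tr}Q+\sqrt n\|Q\|_2^2-C_k\|Q\|_2.$$
If also $\Lambda_k\ge t+\sqrt n$, the left side of the first inequality is at least $1/\sigma_1$. Combining the two inequalities and minimizing over $\|Q\|_2$ gives
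$$\sigma_1h_1^T(t-W)^{-1}h_1\ge1-C_k^2/\sqrt n.$$
Consequently, with probability at least $0.9$ for large $n$,
$$\lambda_1\big(W+\sigma_1(1-C_k^2/\sqrt n)^{-1}h_1h_1^T\big)\ge t.$$
(This inequality is automatic when $W\not<t$.)

The law of $W$ is orthogonally invariant, and $|h_1|^2=n+O(\sqrt n)$ in probability. So there is $C'$ such that
$$\mathbb P\big(\lambda_1(W+\sigma_1zz^T)\ge t\big)\ge0.8$$
for every deterministic $z$ with $|z|^2\ge n+C'\sqrt n$.

Let the first row $z$ of $Y$ have i.i.d. bounded symmetric entries of variance 1, with $\operatorname{Var}(z_1^2)\ge100C'^2$. Let the other rows be Gaussian. Then (Q) holds with bounded $K$. By the central limit theorem, $\mathbb P(|z|^2\ge n+C'\sqrt n)\ge0.4$ for large $n$. Hence
$$\liminf_n\mathbb P\big(n\lambda_1\ge e_1+5\sqrt{k_0n}\big)\ge0.32.$$
Since $N/\sqrt n$ has a positive finite limit, comparison with (20) shows that statement 2 of Theorem 1 fails. ∎
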